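\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\HH}{\mathbb H}
\newcommand{\uu}{\mathfrak u}
\newcommand{\oo}{\mathfrak o}
\newcommand{\DD}{\mathcal D}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Recurrent quasi-isometries of nilpotent groups]{Recurrent quasi-isometries of nilpotent groups are homomorphisms modulo step two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every simply connected nilpotent Lie group $H$ has a characteristic subgroup $F$ of step at most two such that every recurrent quasi-isometry onto $H$ agrees, modulo $F$, with a homomorphism, up to an error smaller than any power of the distance. Recurrent quasi-isometries exist whenever quasi-isometries do. It follows that quasi-isometric nilpotent groups become isomorphic after dividing each by the commutator subgroup of a normal subgroup of step at most two.
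\end{abstract}

\maketitle

\section{Introduction}

A locally compact geodesic space that is homogeneous and self-similar is a Carnot group \cite{LD}, and the group law can be recovered from the biLipschitz class of the distance \cite{P89}. A general nilpotent Lie group is self-similar only in the limit of large scales. Whether its coarse geometry still determines its law is a basic question of Geometric Group Theory. The conjecture is that quasi-isometric simply connected nilpotent Lie groups are isomorphic \cite{Cor}.

Asymptotic cones see a quasi-isometry on a ball of radius $R$ only up to $o(R)$, and the part of the law that is not graded is lost in that error. In this paper we reduce the error to $R^\varepsilon$, for arbitrary groups, modulo a subgroup of step two.

All groups are connected, simply connected and nilpotent, and we identify them with their Lie algebras. We write $|g|$ for the distance from $1$ to $g$ in a left-invariant Riemannian metric. The \emph{increments} of a map $f$ are
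$$f_x(g):=f(x)^{-1}f(xg).$$

\begin{definition}
Let $f:G\to H$ be a Lipschitz quasi-isometry with $f(1)=1$. The closure $\Omega(f)$ of $\{f_x:x\in G\}$ under locally uniform convergence is a compact $G$-space. We call $f$ \emph{recurrent} if $\Omega(f)$ is minimal.
\end{definition}

Every quasi-isometry is at bounded distance from a Lipschitz one, and every compact $G$-space contains a minimal one. So two quasi-isometric groups are always related by a recurrent quasi-isometry.

\begin{theorem}\label{main}
Every group $H$ has a characteristic subgroup $F$ of step at most two with the following property. For each recurrent quasi-isometry $f:G\to H$ there is a surjective homomorphism $\varphi:G\to H/F$ such that, for all $\varepsilon>0$,
$$d\big(f(g)F,\varphi(g)\big)\le C_\varepsilon(1+|g|)^\varepsilon,\qquad \forall g\in G.$$
The kernel $E$ of $\varphi$ has step at most two.
\end{theorem}

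\begin{corollary}\label{cor}
If $G$ and $H$ are quasi-isometric, then there are normal subgroups $E\subset G$ and $F\subset H$ of step at most two such that $G/[E,E]\cong H/[F,F]$.
\end{corollary}

The corollary applies to finitely generated nilpotent groups through their Malcev completions. It gives $G\cong H$ whenever the characteristic subgroups of $H$ of step at most two are abelian.

We do not prove the full conjecture. What is left is a quadratic obstruction with values in $[F,F]$, and our error bound does not suffice to average it away. Nor do we remove recurrence from Theorem \ref{main}. It is used only in Section \ref{sec:blow}.

Earlier work on the conjecture has mostly produced invariants: the associated Carnot group \cite{P83,P89}, the Betti numbers \cite{Sha}, the real cohomology algebra \cite{Sau,GK,AY}, and Dehn functions \cite{LPT}. Large-scale information on the maps themselves is in \cite{KMX1,MST}. The preprint \cite{Das} claims the conjecture, deducing it from the same statement for integrable measure equivalence. That statement conflicts with the classification in \cite{DLT}, and we do not use it.

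Several of our tools are borrowed. Averaging over $\Omega(f)$ comes from \cite{Sha,AY}, the comparison of parallel cosets from \cite{Xie,LDX}, and the rank-one criterion from \cite{OW}. Almost maximal derivatives are used in \cite{BJLPS}, and extremal averages of quasi-isometries in \cite{MST}. Lemma \ref{link} is a dimension count in the style of \cite{Gro}.

The main new step is to blow down along a filtration chosen by the map. We take a minimal filtration that is respected by $f$ and is long in one or two special directions. The limit maps then turn out to preserve a foliation that allows us to shrink the filtration further.

\subsection*{Examples}
The following maps illustrate the role of $F$.

1. Euclidean spaces and Heisenberg groups have infinite-dimensional groups of biLipschitz maps. In step at most two one may take $F=H$, and the theorem says nothing.

2. Let $H$ be the group of $k$-jets of functions on $\R$, with $k\ge2$. Adding the jet of a function with bounded $(k+1)$-st derivative is a biLipschitz map, usually far from every homomorphism. It is the identity modulo the abelian ideal of codimension one.

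\section{The results that we quote}

We write $N=V_1\oplus\dots\oplus V_s$ for a Carnot group. A map is \emph{affine} if it is a homomorphism followed by a left translation.

\begin{theorem}[Pansu \cite{P83,P89}]\label{pansu}
Blow-downs of a quasi-isometry, with arbitrary base points, subconverge to biLipschitz maps between the associated Carnot groups. A biLipschitz homeomorphism between Carnot groups is differentiable almost everywhere, and its differentials are graded isomorphisms.
\end{theorem}

\begin{theorem}[Xie \cite{Xie}, Kleiner--M\"uller--Xie \cite{KMX1,KMX2}]\label{kmx}
Suppose that the graded automorphisms of a nonabelian Carnot group $N$ act irreducibly on $V_1$, and that $\ad Y$ has rank at most one for some nonzero $Y\in V_1\otimes\C$. Then $N$ is the quotient of a product of real, or of complex, Heisenberg groups by a subspace of the second layer, and the factors embed in $N$. Every biLipschitz homeomorphism of $N$ permutes the coset foliations of the factors. Those of a complex Heisenberg group are affine.
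\end{theorem}

\begin{theorem}[H\"ormander \cite{Hor}]\label{hor}
Let $L=\sum X_i^2+Y$ be a homogeneous left-invariant operator on a graded group generated by the real vector fields $X_i$ and $Y$. Then $L$ is hypoelliptic. By the interior estimates and scaling, a function $u$ of polynomial growth is a polynomial whenever $Lu$ is one.
\end{theorem}

We also use that isometries of Carnot groups are affine \cite{LDO}.

\section{Germs and invariant ideals}

Our limits have to remember polynomial rates. We therefore work with sequences along an ultrafilter, omitting the index, and with a parameter $r\to\infty$. A quantity is \emph{moderate} if it is at most $r^{o(1)}$, and \emph{negligible} if it is at most $r^{-c}$ for some $c>0$. Moderate numbers modulo negligible ones form a field $\K$. In this section and the next, equalities hold up to negligible errors and $O(\cdot)$ allows moderate constants.

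One diagonal argument is used throughout. A relation that holds for all moderate arguments holds, with a fixed error $r^{-c}$, for arguments of size $r^\varepsilon$ when $\varepsilon$ is small. So we may subdivide segments into $r^\varepsilon$ pieces, and mollify or rescale by $r^{\pm\varepsilon}$.

\begin{definition}
Let $N$ be a fixed group graded by positive real weights, with a homogeneous quasi-distance. A \emph{germ} is a sequence of maps $\Phi:N'\to N$ with $\Phi(1)=1$, where $N'$ is graded with moderate structure constants, such that, on the ball of radius $r^\varepsilon$ for some $\varepsilon>0$ and up to negligible errors, $\Phi$ is invertible and biLipschitz with moderate constant. Its \emph{self-maps} are the maps $\Phi\circ L_g\circ\Phi^{-1}$, where $L_g$ is a left translation.

A \emph{system} is a set of germs with the same target. A real graded ideal $I\subset N$ is \emph{invariant} if each germ maps the cosets of some graded ideal $I'\subset N'$, defined over $\K$, onto the cosets of $I$.
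\end{definition}

Sometimes $N$ will be Carnot and carry a \emph{second grading} by nonnegative weights, such that, for each $a$, the part of $V_1$ of second weight at most $a$ generates an invariant ideal. Then all ideals and linear forms on $N$ are taken homogeneous for both gradings.

A \emph{character} is a homogeneous linear form vanishing on brackets. We denote by $F$ the smallest real graded ideal modulo which all germs of the system are affine. Every graded ideal containing $F$ is invariant.

\begin{lemma}\label{basic}
Let $Y\in N'$ have weight $b$.
\begin{enumerate}
\item The increments along $Y$ lie in the subgroup generated by the weights $\le b$. In particular, characters of weight $>b$ are constant along $Y$. A germ between Carnot groups is the horizontal lift of its first layer.
\item If, modulo an ideal, $\Phi$ is constant along $Y$, then it is so along the ideal generated by $Y$.
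\item If a character of $\Phi$ is affine on each line in the direction $Y$, then its slope is the same on all these lines.
\item If $N$ is generated by the weights $\le1$ and an invariant ideal $I$ has only weights $>1$, then $\Phi(sx)\Phi(x)^{-1}$ does not depend on $x$, for $s\in I'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over a step $e^{hY}$, a component of weight $a$ of the increment is $O(h^{a/b})$. If $a>b$, the sum of $1/h$ such terms is negligible. This gives (1). It also gives (4): the group $N'$ is generated by the weights $\le1$, by (1) for $\Phi^{-1}$, and the increments at $x$ and at $sx$ differ by an element of $I$.

For (2), the increments along $\Ad(g)Y$ are $O(|g|)$ modulo the ideal, whatever their length. Take $|g|\le r^{-\delta}$ and lengths up to $r^\varepsilon$, with $\delta\ll\varepsilon$. Boundedly many such segments reach every moderate point of the ideal generated by $Y$.

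For (3), two lines in the direction $Y$ are at distance $O(t^{(1-c)/b})$ at time $t$.
\end{proof}

For an ideal $I$, put $I^\natural:=\{Y\in I:[N,Y]\subset[I,I]\}$.

\begin{lemma}\label{avg}
Let $I$ be invariant. Then $[F,I]\subset[I,I]$. Let $\Theta$ be the increment of $\Phi$ along a coset of $I'$, taken modulo $[I,I]$, and let $\gamma$ be a weight. Along directions in $I'_\gamma$, the component $\Theta_\gamma$ is affine modulo $I^\natural$. Along directions in $(I')^\natural_\gamma$, it lies in $I^\natural$.
\end{lemma}

\begin{proof}
Let $B_T$ be the ball of radius $T=r^\varepsilon$ in the Riemannian metric of $I'$. Average the increments of $\Theta$ over a set $B_Tp$, with $p\in B_{T^{1+\varepsilon}}$. This is a F\o lner set, so the average is a moderate linear map
$$M:I'/[I',I']\to I/[I,I].$$
Over lengths $T^{1+\varepsilon}$, the increments of $\Theta$ are integrals of such maps, with negligible relative error. Hence their images span $I/[I,I]$.

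Every F\o lner average preserves weights. Indeed, along a direction of weight $b$ the components of larger weight are constant, and those of smaller weight grow sublinearly.

Let $g\in N'$. Modulo $I$, the element $k=\Phi_y(g)$ is the same for all $y$ in the coset. For $i\in I'$ we have
$$\Phi_{yg}(g^{-1}ig)=\Phi_y(g)^{-1}\,\Phi_y(i)\,\Phi_{yi}(g).$$
So $\Ad(k^{-1})M\Ad(g)$ is a F\o lner average on the parallel coset, and it preserves weights. Its weight-preserving part is $M$. Therefore
\begin{equation}\label{equiv}
\Ad(k)M=M\Ad(g).
\end{equation}
Thus the action of $k$ on $I/[I,I]$ depends only on $g$. This says that $\Phi$ is affine modulo the kernel of the action, which is the first claim.

Every $k$ occurs in \eqref{equiv}, so $M$ sends fixed vectors to fixed vectors. For $Y\in I'_\gamma$, the vector $(\Ad(k)-1)MY$ depends only on the components of $\Theta$ of weight $>\gamma$. These are constant along the ideal of $I'$ generated by $I'_\gamma$. So $MY$ is constant along $Y$, modulo fixed vectors. This proves the other claims over lengths $T^{1+\varepsilon}$, and rescaling gives them over moderate lengths.
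\end{proof}

The same proof applies to $\Phi^{-1}$. In particular $[F',I']\subset[I',I']$.

\begin{lemma}\label{cover}
Let $N$ be generated by the weights $\le1$, and let $I_1\subsetneq I$ be invariant ideals with none in between. Then one of the following holds.
\begin{enumerate}
\item $I/I_1$ has dimension one and all germs are affine along it.
\item $I/I_1$ is generated, as an algebra, by its lowest weight space $C$. The weight $\gamma$ of $C$ is at most $1$, and $I^\natural_\gamma$ maps onto $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work modulo $I_1$. By Lemma \ref{basic}, a subspace of $C$ preserved by the germs generates an invariant ideal. So $C$ generates $I$ as an ideal, and no proper nonzero subspace of $C$ is preserved.

Suppose that all germs are affine along $C$. Then $C=\R c$ and $\Phi_x(e^{tY})=e^{tc}$. Along $\Ad(g)Y$, the map $\Theta$ differs from a fixed average $M$ by $O(|g|)$. As in Lemma \ref{basic}(2), we get $\Theta=M$. By \eqref{equiv}, $[N,I]$ is then invariant, hence zero. This is (1).

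Otherwise $\gamma\le1$, by Lemma \ref{basic}(4). Apply Lemma \ref{avg} before dividing by $I_1$. It shows that the image of $I^\natural_\gamma$ in $C$ is nonzero and preserved, so it is $C$. Thus $I=C+[I,I]$ modulo $I_1$, which gives (2).
\end{proof}

Suppose that we are in case (2) and that $I\subset F$. Put $J=[I_1,I_1]$. By Lemma \ref{avg}, $I_1/J$ is central in $I/J$. A lift of $C$ generates a Carnot group $N_C\subset I/J$, with commutator subgroup $[I,I]/J$. We call $N_C$ a \emph{block}.

On each coset of $I'$, horizontal lifting gives a germ $N'_C\to N_C$. To see that it is well defined, let $s\in I_1'$ be the end point of a horizontal path. Left translation by $s$ does not change the $C$-component of $\Phi$, so it multiplies the lift by a constant $\alpha(s)$, and $\alpha$ is a graded homomorphism. If $s\in J'$ has weight $a$, then $\alpha(s)$ is given by characters of $I_1$ of weight $a$. These are constant along $s$, by Lemma \ref{basic}(1,2), so $\alpha(s)=1$.

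The system of these germs is \emph{irreducible}: it preserves no proper nonzero subspace of the first layer. Indeed, the matching subspace of the source would be the same on all cosets, since parallel cosets coincide after scaling down by $r^\varepsilon$.

We call a system \emph{good} if each of its blocks is abelian or a Heisenberg group.

\section{A source of invariant ideals}

\begin{lemma}\label{link}
Let $h=r^{-\varepsilon}$, with $\varepsilon$ small. For $t=0,h,\dots,1$, let $\Psi_t$ be maps onto the Heisenberg group $\HH^n$ that are left translates of germs, with uniform constants. If consecutive maps are $O(h^\theta)$ apart for some $\theta>1/2$, then $\Psi_1=\Psi_0$.
\end{lemma}

\begin{proof}
There are two disjoint smooth horizontal $n$-spheres with nonzero linking number. Indeed, take two whose projections to $\R^{2n}$ meet transversally, and translate one vertically through a crossing.

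Suppose $\Psi_1(p)\ne\Psi_0(p)$. Place a copy $S_1,S_2$ of this link at $p$, of small but not negligible size. We can arrange that $\Psi_1(S_1)$ lies in a small ball far from $\Psi_0(S_2)$. For all $g$ in a ball of non-negligible radius, $g\Psi_0(S_2)$ links $\Psi_0(S_1)$ and does not link $\Psi_1(S_1)$. So it passes within $O(h^\theta)$ of some $\Psi_t(S_1)$.

Each of these images of spheres is covered by $O(h^{-n\theta})$ balls of radius $h^\theta$. Hence the set of such $g$ has measure
$$O\big(h^{-1}h^{-2n\theta}h^{(2n+2)\theta}\big)=O(h^{2\theta-1}).$$
This is negligible, a contradiction.
\end{proof}

\begin{proposition}\label{core}
Consider a good system whose target $N$ is generated by the weights $\le1$. Let $\ell\ne0$ be a homogeneous linear form of weight $m>1$. Let $\uu$ be one of the following:
\begin{enumerate}
\item a homogeneous subspace of weight $1$ with $\ell([\uu,N])=0$;
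\item the span of $X\in N_{1/2}$ and $Y\in N_1$, where $\ell([X,[X,\cdot]])=\ell([Y,\cdot])$.
\end{enumerate}
Let $\oo$ be the part of $V_1$ of second weight zero, or $\oo=0$ if there is no second grading. If $\ell$ vanishes on the subalgebra generated by $\uu+\oo$, then $\uu+\oo$ lies in a proper invariant ideal.
\end{proposition}

\begin{proof}
We may assume that $F+\uu+\oo$ generates $N$, since otherwise it generates a proper invariant ideal.

\emph{Case 1: $\ell([F,F])=0$.} Divide $N$ by the largest ideal in $\ker\ell$. The quotient is not generated by $\uu+\oo$. So it has a nonzero character $\chi$ vanishing on $\uu+\oo$. This $\chi$ is a combination of forms $\ell\circ\ad X_1\cdots\ad X_j$.

Let $\psi$ be a self-map, translated so that it fixes $1$. Then $v(y)=y^{-1}\psi(y)$ lies in $F$. For $W$ of weight $b$,
$$v(ye^{hW})=\Ad(e^{-hW})v(y)\cdot\sigma,\qquad \sigma\in F,\quad|\sigma|=O(h^{1/b}).$$
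So a form $\lambda$ of weight $>b$ that vanishes on $[F,F]$ satisfies
\begin{equation}\label{lin}
W\lambda(v)=-\lambda([W,v]).
\end{equation}
Put $u=\ell(v)$. Then $Wu=0$ for $W\in F$ of weight at most $1$, and for $W\in\uu$ in case (1). In case (2) we get $(X^2+Y)u=0$. The estimates of Theorem \ref{hor}, on the free nilpotent group on $X$ and $Y$, show that $u$ is a polynomial along $X$ and along $Y$.

By \eqref{lin}, $\chi(v)$ is a left-invariant derivative of $u$. Since $N$ is nilpotent, it is a polynomial along all these directions too. It is constant along $\oo$. Its increments are moderate, so it is affine on each line, and the slopes are constant by Lemma \ref{basic}(3). Thus $\chi(v)$ is a homomorphism.

Left translations have sublinear displacement at large scales, and so has $\psi$. Hence $\chi(v)=0$. As this holds for all self-maps, $\chi\circ\Phi$ is affine. The ideal $\ker\chi$ is the required one.

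\emph{Case 2: $\ell([F,F])\ne0$.} Choose a minimal invariant $I\subset F$ with $\ell([I,I])\ne0$, and a maximal invariant $I_1\subsetneq I$. Then $\ell$ vanishes on $J=[I_1,I_1]$. The block is a Heisenberg group $\HH$, generated by $C$ in weight $\gamma=m/2>1/2$.

The projection to $C$ and the form $\ell$ define a homomorphism $\pi:I\to\HH$. Lift $C$ into $I^\natural_\gamma$. The forms $\ell([\cdot,c])$, for $c\in C$, are characters of $N$, because $[N,[I,I]]\subset J$. They define an extension $q:N\to C$ of the projection, and $q(\uu+\oo)=0$. By Lemma \ref{avg}, $\pi$ turns conjugation by $v\in F$ into conjugation by $q(v)$.

Let $S'$ be the ideal $(I')^\natural_\gamma+[I',I']$. For $s\in S'$ put $\Psi_x(s)=\pi(\Phi_x(s))$. By Lemma \ref{cover}, applied along a chain below $I_1$, the group $J'$ lies in the ideal of $I_1'$ generated by the weights $\le1$. On $I_1$ the form $\ell$ is a character of weight $m>1$. So $\Psi_x$ factors through the block $\HH'$ of the source, and it is the germ of the block.

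In case (2) we need the identity
\begin{equation}\label{ham}
\ell([Y,\Phi_x(s)])=0,\qquad\forall s\in S'.
\end{equation}
Let $X'\in N'_{1/2}$ correspond to $X$ modulo $F$, and put $w(t)=\Phi(xe^{tX'})^{-1}\Phi(xse^{tX'})$. Since $\gamma>1/2$, the map $q\circ\Phi$ is constant along $X'$. So the first layer of $\pi(w(t))=\Psi_{xe^{tX'}}(s)$ does not depend on $t$, and then neither does its horizontal lift. Both $m$ and $m-1/2$ exceed $1/2$. As in \eqref{lin}, we obtain
$$\tfrac{d}{dt}\ell(w)=-\ell([X,w]),\qquad \tfrac{d}{dt}\ell([X,w])=-\ell([Y,w]).$$
Since $\ell(w)$ is constant, \eqref{ham} follows.

Now let $W'\in N'$ have weight $b\le1$, satisfy $[W',S']\subset J'$, and correspond modulo $F$ to some $W\in\uu$, possibly zero. We claim that $q\circ\Phi$ is constant along $W'$. This is clear if $b<\gamma$. Otherwise write $k=\Phi_x(e^{hW'})=e^{hW}v$, with $v\in F$. Then
$$\Phi_{xe^{hW'}}(s)=k^{-1}\,\Phi_x(e^{hW'}se^{-hW'})\,k\,\sigma,\qquad \sigma\in I,\quad|\sigma|=O(h^{1/b}).$$
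Apply $\pi$. Conjugation by $e^{hW}$ has no effect in case (1). In case (2), by \eqref{ham}, it changes the central coordinate by $O(h^2)$. Hence $\Psi_{xe^{hW'}}$, translated on the left by $q(k)$, is within $O(h^{\gamma/b})$ of $\Psi_x$ in the Carnot distance of $\HH$. Since $\gamma/b>1/2$, Lemma \ref{link} applies. Evaluating at $s=1$, we see that the product of the successive $q(k)$ is trivial. This proves the claim.

Let $K'$ be the ideal generated by all such $W'$ and by the directions corresponding to $\oo$. Then $q\circ\Phi$ is constant along $K'$. The condition $[W',S']\subset J'$ can always be arranged by adding an element of $S'$. So $N'=K'+S'$, and $N'/K'$ is a quotient of $\HH'$. The first layer injects in it, because $\Psi_x$ is injective.

If $N'/K'$ is abelian, then $\Psi_x$ descends to a bijection of first layers, and $\ker q$ is invariant. If $N'/K'=\HH'$, let $\rho'$ be the projection. The map $\Psi_1\circ\rho'\circ\Phi^{-1}$ sends each polygon with sides of weight $\le1$ to the horizontal lift of its image under $q$. So it is a homomorphism $N\to\HH$. Its kernel is invariant and contains $\uu+\oo$.
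\end{proof}

\section{Blow-downs of recurrent maps}\label{sec:blow}

From now on $\Omega$ is a finite union of minimal sets of quasi-isometries onto $H$. In this section $N$ is the Carnot group of $H$. A \emph{limit self-map} is a map $\Phi\circ L_g\circ\Phi^{-1}$, where $\Phi$ is a blow-down of maps in $\Omega$. Its displacement is sublinear, so it is a translation if it is affine.

\begin{proposition}\label{flag}
There is a chain of graded ideals $0=A_0\subset\dots\subset A_n=N$ whose coset foliations are preserved by all limit self-maps. Each $A_k/A_{k-1}$ either has dimension one, or is generated in degree one and has commutator subgroup of dimension at most one.
\end{proposition}

We first need a linear estimate. Let $\bar N$ be a Carnot group, $\tilde N$ a free Carnot group of large step, and $D:\tilde N\to\bar N$ a graded surjection. If $\Psi:\tilde N\to\bar N$ is Lipschitz and $v=D^{-1}\Psi$ is the pointwise quotient, then for horizontal $X$
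\begin{equation}\label{contact}
Xv+[DX,v]=Xv_1+O\big(|v|\,|Xv_1|+|v|^2\big).
\end{equation}
Here $v_1$ is the first layer of $v$, and the error is affine in $Xv_1$. The linearized system is
\begin{equation}\label{system}
Xv+[DX,v]\in V_1.
\end{equation}

\begin{lemma}\label{elliptic}
\begin{enumerate}
\item Suppose that $\ad Y$ has rank at least two for all nonzero $Y$ in the complexified first layer of $\bar N$. Then every derivative of $v$ of high enough order is a left-invariant differential operator applied to the equations \eqref{system}. In particular, solutions are polynomials.
\item Suppose that $\bar N$ has step two, that $\dim V_2=2$, and that $\ell([\cdot,\cdot])$ is nondegenerate for all nonzero $\ell\in V_2^*$. Let $v$ be a solution of polynomial growth such that $v_1$ is constant along the ideal generated by the relations of degree at most two of $\bar N$. Then $v$ is a polynomial.
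\end{enumerate}
\end{lemma}

\begin{proof}
(1) The system presents a graded module $\mathcal M$ over the enveloping algebra of $\tilde N$. A solution of the symbol equation at a complex $\xi\ne0$ satisfies $\xi(X)v_{j+1}=-[DX,v_j]$. Then $\ad v_1$ has rank at most one, so $v=0$. Hence $\mathcal M/[\tilde N,\tilde N]\mathcal M$ has finite dimension.

By induction it suffices to show that $\dim\mathcal M/z\mathcal M<\infty$ implies $\dim\mathcal M<\infty$, when $z$ is a homogeneous central sum of commutators. The module is then finitely generated over $\R[z]$. On $\mathcal M\otimes\R(z)$ the scalar $z$ has trace zero, so this space vanishes, as required.

(2) Let $u_1,u_2$ be the coordinates of $v_2$, and $\omega_1,\omega_2$ the corresponding forms. Then $Xu_2=(TX)u_1$, where $T=\omega_1^{-1}\omega_2$ has no real eigenvalue. Let $\sum a_{ij}[X_i,X_j]$ be a relation, with $a$ antisymmetric. Derivatives of $v$ along it are polynomials, because a solution with $v_1=0$ is a polynomial. So $\sum a_{ij}X_i(TX_j)u_1$ is a polynomial.

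For some relation, the symmetric part of this operator is positive definite. If not, there would be a positive semidefinite form $\sigma\ne0$ with $\sigma(\cdot,T\cdot)-\sigma(T\cdot,\cdot)$ in the span of $\omega_1$ and $\omega_2$. Conjugate generalized eigenspaces of $T$ are orthogonal for both $\omega_i$. They would then be orthogonal for $\sigma$, which forces $\sigma=0$. Now Theorem \ref{hor} applies to $u_1$, and $u_1$ determines $v_1$.
\end{proof}

Consider a map onto a group with Carnot quotient $\bar N$, which is uniformly biLipschitz on a range of scales. For a ball $B$, let $\beta(B)$ be the uniform distance on $B$ from its first layer in $\bar N$ to the affine functions, divided by the radius. We define the distance between $B(x,\rho)$ and $B(x',\rho')$ as
$$|\log(\rho/\rho')|+\log\big(1+d(x,x')/\max(\rho,\rho')\big).$$
Let $\eta$ bound the failure of the rescaled map to be horizontal for the graded law. For maps in $\Omega$ we have $\eta=O(1/\rho)$.

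\begin{lemma}\label{decay}
Let $\bar N$ be as in Lemma \ref{elliptic}, where in case (2) it is the full quotient of step two. There are $\beta_0>0$ and $K$ with the following property. If the supremum $\beta^*$ of $\beta$ within distance $K$ of $B$ is at most $\beta_0$, then $\beta(B)\le\frac12\beta^*+\eta^{1/2}$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $K\to\infty$ and $\beta^*\to0$. Rescale $B$ to unit size and pull the maps back to $\tilde N$. Let $D$ be the best affine approximation. Its limit is surjective.

The functions $v_1/\beta^*$ converge locally uniformly, and the limit grows at most like $|x|\log|x|$. By \eqref{contact}, the other layers of $v/\beta^*$ converge too. Since $Xv_1$ is bounded and tends weakly to zero, and $\eta=o(\beta^*)$, the limit solves \eqref{system}. Its first layer is a polynomial of subquadratic growth, hence affine. This contradicts $\beta(B)>\frac12\beta^*$.
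\end{proof}

\begin{lemma}\label{extremal}
Let $\bar N$ be a graded quotient of $N$ as in Lemma \ref{elliptic}(1). Then all blow-downs of maps in $\Omega$ are affine after projection to $\bar N$.
\end{lemma}

\begin{proof}
We may assume that $\Omega$ is minimal. Call a ball \emph{bad} if $\beta>\beta_0$ or its radius is at most $1$. By Lemma \ref{decay}, $\beta$ decays exponentially in the distance to the bad balls. So it suffices to bound the radii of bad balls. By minimality, it suffices to do so for one map in $\Omega$.

Let $D(x,\rho)$ be the average of the horizontal derivative of the first layer, against a fixed nonnegative bump rescaled to $B(x,\rho)$. Let $\mu=\limsup_{\rho\to\infty}\sup_x|D(x,\rho)|$, in a Euclidean norm. Choose balls $B(x,R)$ with $R\to\infty$ and $|D(x,R)|\to\mu$. The derivative of the blow-down has norm at most $\mu$, and its average has norm $\mu$. So it equals a constant $D$ on the unit ball.

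Consider the balls $B(y,\rho)$ with $\rho\le R/100$ and $d(x,y)\le R/4+\sqrt{\rho R}$. Among them choose a bad ball $B(y,\rho_0)$ of almost largest radius. Then $\rho_0=o(R)$. If $\rho_0$ stays bounded, a limit of the maps $f_x$ has no large bad balls, and we are done.

Suppose that $\rho_0\to\infty$. For some $a>0$ and all intermediate radii,
$$\beta(B(y,\rho))\lesssim(\rho_0/\rho)^a+(\rho/R)^a.$$
Rescale by $\rho_0$ at $y$ and pass to the limit. We get a Lipschitz map $\Psi$ that is not affine. Its horizontal derivative has norm at most $|D|$, and its averages satisfy $|D(1,\rho)-D|\lesssim\rho^{-a}$. Let $V(\rho)$ be the mean square distance of the derivative from $D$ on the ball of radius $\rho$. The bound on the norm gives
\begin{equation}\label{cacc}
V(\rho)\lesssim|D(1,C\rho)-D|\lesssim\rho^{-a}.
\end{equation}

Rescale the ball of radius $\rho$ to unit size, and translate $\Psi$ so that $v$ has mean zero. Let $A(\rho)=\|v_1\|_{2}$, and let $e(\rho)$ be the $L^1$ norm of the error in \eqref{contact}. The Poincar\'e inequality, applied layer by layer, gives $e(\rho)\lesssim A(\rho)V(\rho)^{1/2}\lesssim V(\rho)$.

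Any test function is a telescoping sum of normalized test functions at the scales $2^j$, each with many vanishing moments. Each of these is a sum of derivatives of high order of test functions. So, by Lemma \ref{elliptic}(1), any smooth average of $Xv_1$ at scale $\rho$ is $\lesssim\sum_{j\ge0}e(2^j\rho)$. By \eqref{cacc}, and by mollifying $v_1$ at a small scale $\theta$, we get
$$V(\rho)\lesssim\sum_je(2^j\rho),\qquad A(\rho)\lesssim\theta V(C\rho)^{1/2}+C_\theta\sum_je(2^j\rho).$$
Therefore $S=\sup_{\rho\ge\rho_1}\rho^aV(\rho)$, which is bounded independently of $\rho_1$, satisfies
$$S\le C\theta S+C_\theta\,\rho_1^{-a/2}S^{3/2}.$$
For $\theta$ small and $\rho_1$ large this forces $S=0$. So $\Psi$ is affine, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flag}]
We divide $N$ successively by ideals that are invariant under all graded automorphisms. Suppose that the current quotient has nonzero elements $Y\in V_1\otimes\C$ with $\ad Y$ of rank at most one. Let $C$ be a minimal invariant real subspace of their span.

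If $C$ does not generate an abelian algebra, then some such $Y$, with $\ad Y=\xi\otimes Z$, has $\xi(C)\ne0$. The map $\xi\otimes Y$ is a derivation, so $Y\in C\otimes\C$. Thus Theorem \ref{kmx} applies to the group generated by $C$. In either case, divide by the ideal generated by $C$ and continue. The process ends at a quotient to which Lemma \ref{extremal} applies.

Blow-downs preserve all these ideals, by Theorem \ref{pansu} and Lemma \ref{basic}. Limit self-maps do not permute the factors of Theorem \ref{kmx}, since their displacement is sublinear. So we obtain a preserved chain in which the first layer of each quotient generates an abelian group, or a real Heisenberg group, or a group along which the maps are affine.

Regard the limit self-maps as a system of constant sequences, refine the chain to a maximal one, and apply Lemma \ref{cover}. The ideals in the source equal those in the target, again by sublinearity.
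\end{proof}

\section{Irreducible blocks}

We call a system \emph{derived} if it is obtained from $\Omega$ by finitely many of the following operations: a moderate correction followed by restriction to a coset, conjugation by a bounded element, rescaling along a filtration, passage to a subquotient or a block, and passage to a limit.

For a derived system with Carnot target, the first layer $V_1$ is a subquotient of the vector space $H$. It is filtered by \emph{degree}, that is, by the images of the lower central series of $H$. Its self-maps are induced by the maps $f\circ L_g\circ f^{-1}$, with $f\in\Omega$. Their first-layer increments along $Y$ are, up to negligible errors, $t^{-1}$ times coordinates of increments of these quasi-isometries along $e^{tY}$, where $t$ is at least a power of $r$. The corrections conjugate increments by moderate elements, which acts trivially on the quotients of the degree filtration.

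For a germ, let $\DD$ be the set of averaged first-layer derivatives of $\Phi$, and $\DD'$ the same set for $\Phi^{-1}$.

\begin{lemma}\label{bounded}
In a derived system with Carnot target, the degree filtration of $V_1$ generates invariant ideals. On the group generated by each of its quotients, the germs are biLipschitz with a uniform constant, for suitable norms in the source. Some moderate linear combination of elements of $\DD$ has a moderate inverse.

In any derived system, $I$ and $I'$ have the same graded dimensions for every invariant ideal $I$.
\end{lemma}

\begin{proof}
The maps $f\circ L_g\circ f^{-1}$ are uniform quasi-isometries. If $Y$ has degree $j$, their increments along $e^{tY}$ have components at most $Ct$ in degree $j$ and at most $Ct^{1-1/j}$ in lower degrees.

Averaging $\Phi\circ L_g$ over $g$ shows that, for $D\in\DD$ and $D'\in\DD'$, the vector $DD'Y$ is an average of difference quotients of self-maps along $Y$. So $\DD\DD'$ preserves the filtration and is uniformly bounded on its quotients. To a term $U$ of the filtration we match the span of $\DD'U$. As unit ball in a quotient of the source we take the convex hull of the images under $\DD'$ of the unit ball. This proves the first two claims.

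By Theorem \ref{pansu}, on each quotient some element of $\DD$ is invertible with a moderate inverse. A generic combination works for all quotients at once. For the last claim, take a maximal chain of invariant ideals through $I$. By the proof of Lemma \ref{cover}, each step is one-dimensional or an irreducible Carnot group, and Theorem \ref{pansu} applies to it.
\end{proof}

\begin{proposition}\label{good}
If a derived system with Carnot target $N$ is irreducible, then $N$ is abelian or a Heisenberg group. In particular, derived systems are good.
\end{proposition}

\begin{proof}
We use induction on $\dim V_1$, and suppose that $N$ is neither. By Lemma \ref{bounded}, $V_1$ has a single degree and the germs are uniformly biLipschitz. So they have honest biLipschitz limits after rescaling any moderate ball to unit size. Let $\Gamma$ be the group generated by the differentials of the self-maps of these limits. Those self-maps are induced by limit self-maps in the sense of Section \ref{sec:blow}, because the translation can be chosen to move the base point by a bounded word in lifts of $V_1$.

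\emph{Step 1: $\Gamma$ is reducible on $V_1$.} Suppose not. Then $V_1$ is a subquotient of a single $A_k/A_{k-1}$ of Proposition \ref{flag}, necessarily in degree one. Lift $V_1$ to $A_k$. The iterated brackets that vanish in $A_k/A_{k-1}$ define an ideal $Z$ of $N$, of codimension at most one in $[N,N]$. The first layer of each self-map is constant along $Z$. By Lemma \ref{basic}(1) and sublinearity, the self-maps commute with left translations by $Z$. So $\Gamma$ fixes $Z$ pointwise.

An irreducible linear group has reductive Zariski closure. Hence $[N,N]$ is a sum of one-dimensional representations, at most one of which is nontrivial. As $V_3$ is a quotient of $V_1\otimes V_2$, it vanishes. As $V_1$ has no central vector and $N$ is not a Heisenberg group, $\dim V_2\ge2$.

If $\dim V_2=2$, some complex combination of the two bracket forms is degenerate, so Theorem \ref{kmx} applies. It shows that $\Gamma$ preserves a proper factor or is trivial.

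If $\dim V_2\ge3$, then $\Gamma$ fixes two independent nondegenerate forms. Its commutant is a division algebra larger than $\R$, so it contains a complex structure $T$. For a Hermitian orthonormal basis $X_i$, the first layer $\psi_1$ of a self-map satisfies
$$\sum\big(X_i^2+(TX_i)^2\big)\psi_1=\pm T\sum[X_i,TX_i]\psi_1.$$
Consider the Hermitian form $X\mapsto[X,TX]$ modulo $Z$. If it is zero or indefinite, we can choose the scalar product so that $\sum[X_i,TX_i]\in Z$. Then $\psi_1$ is harmonic and Lipschitz, hence affine. Otherwise the form is definite, by irreducibility. It is then fixed by $\Gamma$, since $\Gamma$ preserves volume, and $\psi$ is an isometry. In both cases $\Gamma$ is trivial, a contradiction.

So $\Gamma$ preserves a proper nonzero subspace $U_0\subset V_1$. We have to improve this invariance in the limit to an invariance with negligible error.

\emph{Step 2: the case where $\dim V_2\ge2$ and all nonzero bracket forms are nondegenerate.} The limits of the germs form a reducible derived system, which is good by induction. Let $F$ be its ideal. If $[F,F]\ne0$, take a minimal nonabelian invariant $I\subset F$. Then $\dim[I,I]=1$, and Lemma \ref{cover} gives a nonzero $c\in V_1$ with $[N,c]\subset[I,I]$. This contradicts nondegeneracy.

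So $F$ is abelian. By \eqref{lin}, the self-maps give solutions of \eqref{system} in the quotient of step two. Lemma \ref{elliptic} applies to this quotient, through (2) if $\dim V_2=2$ and through (1) otherwise. Thus all limits are affine, and $\beta$ tends to zero on all moderate balls. By Lemma \ref{decay}, $\beta$ is negligible. So the germs are affine, against irreducibility.

\emph{Step 3: the remaining cases.} If some nonzero $\ell\in V_2^*$ gives a degenerate form, let $U$ be its radical. If not, then $\dim V_2=1$ and $V_3\ne0$, and the Jacobi identity forces $\dim V_1=2$. Then take $0\ne\ell\in V_3^*$, and let $U$ be the line with $\ell([U,V_2])=0$. We show that $U$ is preserved, which is the final contradiction.

Fix a germ. For a subspace $W\subset V_1$ and a ball $B$, rescaled to unit size, let $\kappa_W(B)$ be the least $\kappa$ with the following property. For some subspace $W'$, the first-layer increments of $\Phi$ along $W'$ are within $\kappa$ of $W$, and those of $\Phi^{-1}$ along $W$ are within $\kappa$ of $W'$. When $\kappa$ is small, the subspaces $W'$ of neighboring balls differ by at most $C\kappa$.

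\emph{Claim.} Let $\rho,A\to\infty$, with $A\le\log\rho$ and $A\log\rho=o(\log r)$. If some proper nonzero $W$ has $\kappa_W\le1/\rho$ within distance $A\log\rho$ of $B$, then $\kappa_U(B)\le\rho^{-2}$.

To prove it, use $\rho$ as the parameter. Define $\DD$ and $\DD'$ using all balls at distance $o(A\log\rho)$ from $B$. A filtration $w$ of $V_1$ by nonnegative weights defines a box with sides $\rho^{w}$. Consider those $w$ that are at least $3$ on $U$ and for which $\DD\DD'$ is moderate in the norm of the box. The constant $3$ is one of them, and they are closed under minima and decreasing limits. Let $w$ be the least one.

Give the target the norm of this box, and the source the norm obtained from it through $\DD'$. Rescaling at all our balls gives a derived system. Its target is the graded Carnot algebra associated with $w$. The weights $w$ form a second grading, because $\DD\DD'$ is bounded in the original norm. The system is reducible: if $w$ is constant, it preserves $W$. So it is good, by induction.

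Let $\uu$ be the image of $U$ in second weight $3$, and let $\oo$ be as in Proposition \ref{core}. No proper invariant ideal contains $\uu+\oo$. Otherwise $\DD\DD'$ would preserve its first layer up to $\rho^{-c}$, and we could slightly lower $w$ on a homogeneous complement. By Proposition \ref{core}, the leading part of $\ell$ is nonzero on the subalgebra generated by $\uu+\oo$.

If $\ell\in V_2^*$, this means that $\ell$ has second weight zero, so all vectors of positive weight lie in $U$. If $\dim V_1=2$, it means that $\oo\ne0$, with the same conclusion. Thus $\DD\DD'$ preserves $U$ up to $\rho^{-3+o(1)}$. Both $\DD$ and $\DD'$ contain invertible elements with bounded inverses, so the Claim follows.

By Step 1, $\kappa_{U_0}$ tends to zero on all moderate balls. By the Claim, so does $\kappa_U$. Suppose that $\kappa_U(B)$ is not negligible, and let $h(k)$ be the supremum of $\kappa_U$ within distance $k$ of $B$. Let $A\to\infty$ slowly. There is $k=o(\log r)$ with
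$$h\big(k+A\log(1/h(k))\big)\le h(k)^{2/3},$$
since otherwise $h$ would be bounded away from zero at distance $3A\log(1/h(0))$. The Claim then gives $h(k)\le h(k)^{4/3}$, which is absurd. So $\kappa_U$ is negligible and $U$ is preserved.
\end{proof}

\section{Proof of the theorem}

The proof is an induction that restricts maps to cosets, so we need a wider class of maps. A \emph{tame family} is a set of maps $f:G_f\to K$, with $f(1)=1$, with quasi-inverses, and with numbers $d_f\ge2$. On the ball of radius $R$, we require $f$ and its quasi-inverse to be $(\Lambda,\Lambda)$-quasi-isometries, inverse to each other up to $\Lambda$. Here and below, $\Lambda$ stands for any bound of the form $(d_f+R)^{o(1)}$ that is uniform over the family.

The set $\Omega$ is tame. All our other families are obtained from it by restriction to cosets and by bounded conjugations, so their germs form derived systems.

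An ideal $I\subset K$ is \emph{preserved} if each $f$ has an ideal $I'\subset G_f$ such that the increments along $I'$ are within $\Lambda$ of $I$, and conversely for the quasi-inverse. After moving $f$ by $\Lambda$, it sends cosets to cosets. The maps $f_y|_{I'}$, with the numbers $d_f+|y|$, then form a tame family onto $I$.

Let $F$ be the smallest ideal modulo which every $f$ is within $\Lambda$ of a homomorphism. It exists because ideals with this property are closed under intersection. It is preserved.

\begin{lemma}\label{global}
If $I$ is preserved, then $[F,I]\subset[I,I]$.
\end{lemma}

\begin{proof}
Let $R\ge d_f$. Average the increments along $I'$, modulo $[I,I]$, over F\o lner sets whose size is a large power of $R$. By Lemma \ref{bounded}, some combination $M$ of these averages has $\|M^{\pm1}\|\le\Lambda$. As in Lemma \ref{avg}, for $|x|\le R$ the map $\Ad(f(x))^{-1}M\Ad(x)$ is, up to a negligible error, a combination of averages on the coset $xI'$. So it is bounded by $\Lambda$. Its determinant is $\det M$, so its inverse is also bounded by $\Lambda$.

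Let $Q$ be the image of $K$ in $GL(I/[I,I])$. We have shown that $M\Ad(x)M^{-1}$ differs from $\Ad(f(x))\in Q$ by a right factor bounded by $\Lambda$. Being unipotent, $Q$ is the stabilizer of a vector in a rational representation. A polynomial that is bounded by $\Lambda$ on $[0,R]$ has derivative at most $\Lambda/R$. So the differential of $M\Ad(\cdot)M^{-1}$ is within $\Lambda/R$ of a linear map $\varphi_R$ into the Lie algebra of $Q$. This map is within $\Lambda$ of $\Ad\circ f$ on a ball of radius $R^c$.

It follows that $\varphi_R-\varphi_{2R}$ is bounded by a negative power of $R$. The limit is a homomorphism within $\Lambda$ of $\Ad\circ f$. Hence $F$ acts trivially on $I/[I,I]$.
\end{proof}

\begin{proposition}\label{final}
For each of our tame families, $F$ has step at most two.
\end{proposition}

\begin{proof}
We use induction on $\dim K$. Suppose the contrary, and let $K_0\subset F$ be a minimal preserved ideal of step at least three.

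\emph{Case 1: $K_0\ne K$.} Consider the restricted family onto $K_0$, together with its conjugates by the elements of the unit ball of $K$. By induction, its ideal has step at most two. This ideal is normal in $K$. So there is a nonzero linear form $\chi$ on $K_0$, vanishing on $[K,K_0]$, such that each $\chi\circ f_y$ is within $\Lambda$ of a homomorphism $a_y$ on $K_0'$.

Comparing parallel cosets gives $a_y=a_1\circ\Ad(y)$. This is a polynomial in $y$ that is bounded by $\Lambda$, so it is constant. Hence $I=\ker\chi$ is preserved, and it has step at most two. By Lemma \ref{global}, $[K_0,K_0]=[K_0,I]\subset[I,I]$, and $[K_0,[I,I]]\subset[[I,I],I]=0$. So $K_0$ has step at most two, a contradiction.

\emph{Case 2: $K_0=F=K$.} Every proper preserved ideal $I$ has step at most two and satisfies $[K,I]\subset[I,I]$. So it lies in the second center of $K$.

Let $\ell$ be a linear form on $K$ that vanishes on brackets of length four, but not on all those of length three. There are $X,Y\in K$, not both in the second center, with
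\begin{equation}\label{XY}
\ell([X,[X,\cdot]])=\ell([Y,\cdot]).
\end{equation}
Indeed, if the radical of $\ell([\cdot,\cdot])$ contains some $Y$ with $\ell([K,[K,Y]])\ne0$, take this $Y$ and $X=0$. Otherwise choose $X$ with $\ell([X,[X,\cdot]])\ne0$, which is possible by the Jacobi identity. This form vanishes on the radical, so it equals $\ell([Y,\cdot])$ for some $Y$.

By \eqref{XY}, the form $\ell$ vanishes on $[X,Y]$, on $[X,[X,Y]]$ and on $[Y,[X,Y]]$. So it vanishes on every bracket in $X$ and $Y$.

A \emph{filtration} is a function $w\ge0$ on $K$, infinite only at $0$ and invariant under nonzero scalars, with
$$w(a+b)\ge\min(w(a),w(b)),\qquad w([a,b])\ge w(a)+w(b).$$
Let $P_r$ be the box with sides $r^{w(e_i)}$ in an adapted orthonormal basis. We say that $w$ is \emph{respected} if each $G_f$ has a filtration with the same list of weights such that $f_x(P'_r)\subset\Lambda P_r$, and conversely for the quasi-inverse. Here $\Lambda$ is taken at $R=|x|+r$. The lower central filtration is respected, by Lemma \ref{bounded}.

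Among respected filtrations with $w(X)\ge1/2$ and $w(Y)\ge1$, taken together with their source filtrations, choose a minimal one. Zorn's lemma applies. Indeed, along a decreasing chain the boxes are nested and their volumes converge in exponent, so they approach those of the limit up to factors $r^{o(1)}$.

The vectors of positive weight form a preserved ideal. It contains $X$ and $Y$, so it is all of $K$. Thus the graded algebra $N$ associated with $w$ has positive weights. Rescaling the maps $f_x$ by the boxes, along all sequences with $\Lambda=r^{o(1)}$, gives a derived system with target $N$. Let $\bar X\in N_{1/2}$ and $\bar Y\in N_1$ be the images of $X$ and $Y$, possibly zero, and let $\uu$ be their span.

We claim that no proper invariant ideal $I$ contains $\uu$. Suppose that one does. By a diagonal argument, the invariance holds for all $f$, $x$ and $r$ with an error $\Lambda r^{-c}$, where $c>0$ is fixed. The source ideals at neighboring scales and base points agree up to such errors. So, for each $f$, they converge at this rate to one graded ideal $I'$. It has the graded dimensions of $I$, by Lemma \ref{bounded}.

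In the source and in the target, keep the weights on the ideal and multiply those on a complement by $1-\delta$. For small $\delta>0$ this gives smaller filtrations, which still satisfy the constraints on $X$ and $Y$. They are respected, and it suffices to check this along the sides of the new boxes. Along a side in $I'$, the increment lies in $\Lambda P_r$, and its components outside $I$ are smaller by a factor $r^{-c}$. Along any other side, the increment lies in $\Lambda P_{r^{1-\delta}}$. This contradicts minimality and proves the claim.

By Lemma \ref{basic}, the weights $\le1$ generate an invariant ideal. It contains $\uu$, so they generate $N$. Let $m$ be the largest weight of a vector on which $\ell$ is nonzero, and let $\bar\ell$ be the induced form on $N_m$. We have $m>1$, because $\ell$ is nonzero on a triple bracket that contains $Y$ once or $X$ twice, and all weights are positive.

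The identity \eqref{XY} holds for $\bar\ell$, $\bar X$ and $\bar Y$, and $\bar\ell$ vanishes on the subalgebra generated by $\uu$. The system is good by Proposition \ref{good}. So Proposition \ref{core} puts $\uu$ in a proper invariant ideal, which contradicts the claim.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}
By Proposition \ref{final}, the ideal $F$ of each $\Omega$ has step at most two. It grows with $\Omega$. Choose $\Omega$ so that $\dim F$ is maximal. Adding any further minimal set does not change $F$, so $F$ works for all recurrent quasi-isometries onto $H$. It is characteristic, because composing with an automorphism preserves recurrence. The homomorphism $\varphi$ is surjective since $f$ is coarsely surjective. Finally, $f$ restricts to a tame map $E\to F$. By Lemma \ref{bounded}, the lower central series of $E$ and $F$ have the same dimensions.
\qed

\subsection*{Proof of Corollary \ref{cor}}
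Take a recurrent quasi-isometry $f$. Modulo $[F,F]$, the cosets of $F$ are affine spaces. Using a partition of unity, we can therefore move $f$ by $|g|^{o(1)}$ to a smooth map $G\to H/[F,F]$ that lifts $\varphi$ and whose left-invariant derivative $\omega$ is bounded by $|g|^{o(1)}$. It satisfies
$$[\omega X,\omega Y]-\omega[X,Y]=Y(\omega X)-X(\omega Y).$$
Since $F/[F,F]$ is abelian, the left side is an affine function on the space of linear lifts of $\varphi$.

Average $\omega$ over a ball of radius $R$ at distance at most $CR$ from $1$. The average of the right side is at most $R^{-1+o(1)}$. So the average of $\omega$ is within $R^{-1+o(1)}$ of a homomorphism $\varphi_1:G\to H/[F,F]$ that lifts $\varphi$.

Choose the ball near a point of differentiability of a blow-down of $f$. Then $\varphi_1$ is surjective on abelianizations, hence surjective. Its kernel contains $[E,E]$. Since $\dim G=\dim H$ and $\dim[E,E]=\dim[F,F]$, the kernel equals $[E,E]$.
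\qed

\end{document}
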